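\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{notn}[thm]{Notation}

\newcommand\op{\mathcal}
\newcommand\Sp{\mathsf S}
\newcommand\Lo{\mathsf L}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\El}{El}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cosp}{Cosp}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{The Boardman-Vogt stabilization of the little cubes operads}
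\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the operad of $E_m$-algebras in $E_n$ for $n-m\geq 2$, integrally and in a range of degrees that grows with $m$. This determines the stabilization of the little cubes operads $E_c$, $c\geq2$, under the Boardman-Vogt tensor product. The answer is an operad of homotopy automorphisms of discs with holes.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $E_n$ denote the little $n$-cubes operad, and let $\otimes$ denote the derived Boardman-Vogt tensor product. The additivity theorem \cite{dunn}, \cite{HA} states that $E_c\otimes E_m\simeq E_{c+m}$. The functor $-\otimes E_1$ is thus a kind of suspension, for which the operads $E_n$ play the part of spheres. The corresponding $m$-fold loop functor is the right adjoint $\Alg_{E_m}(-)$ of $-\otimes E_m$, and the analogue of $\Omega^mS^n$ is the operad
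$$\Alg_{E_m}(E_n).$$

The space of colours of this operad is the derived mapping space $\Map(E_m,E_n)$, which for $n-m\geq3$ deloops the space of long embeddings of $\R^m$ in $\R^n$ modulo immersions \cite{DH-knots}, \cite{BW-config}, \cite{DT}. Its spaces of operations are the derived counterparts of the spaces of bimodule maps from $E_m$ to the divided powers of $E_n$. Dwyer and Hess \cite{DH} introduced these as the right adjoint of their tensor product of bimodules, with a view to modelling long links; see \cite{ducoulombier} for deloopings of link spaces in this spirit. The operations at the standard inclusion $E_m\to E_n$ determine a reduced operad $\op Z_{m,n}$, the \emph{centralizer} of $E_m$ in $E_n$. For a reduced operad $\op O$, a map $\op O\to \op Z_{m,n}$ is a map $\op O\otimes E_m\to E_n$ that extends the inclusion. Additivity provides a map $E_{n-m}\to\op Z_{m,n}$, and one would like to know what else interchanges with $E_m$.

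In this article we answer this question in a range. Let $G(c)$ be the monoid of homotopy self-equivalences of $S^{c-1}$, and let $G=\colim_cG(c)$. Let $X_k$ be a $c$-dimensional disc with $k$ holes, and let $\Aut_\partial(X_k)$ be the monoid of its homotopy self-equivalences that fix the boundary. Filling in all holes but one gives a map
$$B\Aut_\partial(X_k)\to \big(B\Aut_\partial(X_1)\big)^k,$$
whose fibre we call $\op P_c(k)$. These spaces form an operad $\op P_c$ under gluing, and $G(c)$ acts on it. We put $\widehat{\op P}_c=\op P_c$ for $c\geq3$. For $c=2$ a completion is needed: $\widehat{\op P}_2(k)$ is the classifying space of the group $\Gamma_k$ of automorphisms of the pronilpotent completion of the free group on $\xi_1,\dots,\xi_k$ that conjugate each generator and fix $\xi_1\cdots\xi_k$.

For all $m\geq1$ and $c\geq2$ we construct a map of operads
$$\theta:\Alg_{E_m}(E_{m+c})\to G(m+c)\times_{G(c)}\widehat{\op P}_c$$
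with the following properties (Theorem \ref{thm:main}).
\begin{itemize}
\item The map of colours $\Map(E_m,E_{m+c})\to G(m+c)/G(c)$ is $(m+2c-3)$-connected.
\item The map $\op Z_{m,m+c}(k)\to\widehat{\op P}_c(k)$ is $(m+2c-4)$-connected for every $k$.
\end{itemize}
No localization or truncation of the source is involved. Letting $m$ grow, we obtain the analogue of $\Omega^\infty\Sigma^\infty S^c$ (Corollary \ref{cor:stable}):
$$\colim_m\Alg_{E_m}(E_c\otimes E_m)\simeq G\times_{G(c)}\widehat{\op P}_c.$$
Stable maps from an operad into $E_c$ are therefore described by its actions on homotopy discs with holes.

In codimension two, $\pi_i\Map(E_m,E_{m+2})$ is the $i$th stable homotopy group of spheres for $3\leq i\leq m-1$. For $m\geq2$ the fundamental group of $\op Z_{m,m+2}(k)$ is $\Gamma_k$, and additivity induces Artin's representation of the pure braid group (Corollary \ref{cor:two}). In codimension zero our method applies only to arity truncations, where it shows that $\lim_k\colim_dB\Aut(E_d^{\leq k})\simeq BG$ (Corollary \ref{cor:zero}). We do not treat codimension one.

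For $c\geq 3$ and $m+c\geq 5$, Boavida de Brito and Weiss \cite{BW-torus} identified $\Map(E_m,E_{m+c})$ with a space of locally flat embeddings and deduced that its colimit over $m$ is $G/G(c)$. In that case our statement about colours amounts to classical estimates for such embedding spaces \cite{millett}, \cite{lashof}. Their identification fails in codimension at most two, by work of Krannich and Kupers \cite{KK-disc}. The rational homotopy of the mapping spaces was described by Fresse, Turchin and Willwacher \cite{FTW}, and their connectivity was estimated by G\"oppl and Weiss \cite{GW}, whose tower we use. As far as we know, the description of the colours in codimension two, the description of the centralizer as an operad in any codimension, and the result in codimension zero are new. The groups $\Gamma_k$ are familiar as the target of Milnor's invariants of string links \cite{HL}.

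The proof uses no surgery theory. We start from To\"en's brane action \cite{toen}, \cite{MR}, which maps $E_n$ to an operad $\op D_n$ of cospans of spaces by sending a configuration of cubes to its complement. We describe maps from a Boardman-Vogt tensor product to the operad of cospans (Proposition \ref{prop:bifunctor}). With a theorem of Hopkins on desuspension, this leads to equivalences $\op D_n\simeq\Alg_{E_1}(\op D_{n+1})$ for $n\geq3$ (Theorem \ref{thm:omega}). The other ingredient is that the brane action is highly connected on the Brunnian parts of the configuration spaces (Theorem \ref{thm:artin}). The proofs of Proposition \ref{prop:bifunctor} and Theorem \ref{thm:artin} are calculations of a different nature from the rest, and are given in the appendix.

\subsection*{Conventions}

Limits, colimits, fibres and mapping spaces are taken in the homotopical sense, and $\Sp$ is the $\infty$-category of spaces in a fixed universe. A map is \emph{$r$-connected} if its fibres are $(r-1)$-connected. It is a \emph{monomorphism} if it is an equivalence onto a union of components. The join of two spaces is denoted $K*L$, and $G(n)/G(c)$ is the fibre of $BG(c)\to BG(n)$.

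By an operad we mean a coloured $\infty$-operad, that is, a complete Segal presheaf on the category of trees \cite{CM}. This theory agrees with that of \cite{HA}, tensor products included \cite{HM}. The functor $-\otimes\op O$ has a right adjoint $\Alg_{\op O}(-)$. The tensor product of two trees is the classical Boardman-Vogt tensor product of the operads that they generate. It is the union of the shuffles of the two trees and has at most one operation with given inputs and output \cite[Chapter 4]{HeM}. The product of little cubes induces the equivalence $E_c\otimes E_m\simeq E_{c+m}$ \cite[Theorem 5.1.2.2]{HA}. We write $\Lo=\Alg_{E_1}(-)$, so that $\Lo^m\simeq\Alg_{E_m}(-)$.

An operad $\op Q$ is \emph{unital} if its spaces of nullary operations are contractible, or equivalently if $\op Q\simeq\op Q\otimes E_0$. It is then determined by its values on \emph{closed} trees, those without leaves. We write $C_S$ for the corolla with set of leaves $S$, $\overline C_S=C_S\otimes E_0$ for its closure, and $\op Q(S)=\op Q(\overline C_S)$. Forgetting inputs makes $U\mapsto \op Q(U)$ a cubical diagram indexed by the subsets of $S$. A unital operad is \emph{reduced} if its spaces of colours and of unary operations are contractible. The terminal operad is $\Com$.

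\section{Little cubes and cospans}

In this section we construct the operads $\op D_n$ and the maps that relate them to one another and to the little cubes operads.

\subsection{Families of reduced operads}

The operads that concern us have many colours, but only invertible unary operations.

\begin{defn}
A \emph{family} is a unital operad whose unary operations are all invertible.
\end{defn}

For a space $B$, let $B^\sqcup$ be the family whose value on every closed tree is $B$. A map from a unital operad to $B^\sqcup$ is the same as a functor from its underlying $\infty$-category to $B$, and $\Alg_{\op O}(B^\sqcup)\simeq B^\sqcup$ if $\op O$ is reduced \cite[Section 2.4.3]{HA}. A family $\op Q$ with space of colours $B$ thus has a canonical map to $B^\sqcup$, whose \emph{fibres} $\op Q_b$ are reduced operads. For $\op O$ reduced we obtain
\begin{equation}\label{eqn:fibre}
\Alg_{\op O}(\op Q_b)\simeq\Alg_{\op O}(\op Q)\times_{B^\sqcup}\Com.
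\end{equation}
In particular $\Map(\op O,\op Q)\to B$ has fibres $\Map(\op O,\op Q_b)$.

\begin{rmk}\label{rmk:fibre}
The space $\op Q_b(S)$ is the fibre of the map $\op Q(S)\to B$ that records the output colour. Equivalently, if $D(S)$ is the space of operations whose inputs and output are all equal to $b$, then $\op Q_b(S)$ is the fibre over the identity of the map $D(S)\to D(1)^S$ that forgets all inputs but one.
\end{rmk}

If $\op Q$ is a family and $\op O$ is unital, then $\Alg_{\op O}(\op Q)$ is a family, since equivalences of algebras are detected colour by colour.

\begin{defn}
The \emph{centralizer} $\op Z_{m,n}$ is the fibre of the family $\Alg_{E_m}(E_n)$ at the standard inclusion.
\end{defn}

We measure the connectivity of maps of families as follows.

\begin{defn}
For a cube $F$ indexed by the subsets of $S$, put $M_SF=\lim_{U\subsetneq S}F(U)$. A map of cubes $F\to F'$ is \emph{$r$-cartesian} if its \emph{relative matching map}
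$$F(S)\to F'(S)\times_{M_SF'}M_SF$$
is $r$-connected. A map of families is \emph{$r$-cartesian in arity $s$} if the induced map of cubes is $r$-cartesian for $|S|=s$.
\end{defn}

\begin{rmk}\label{rmk:reedy}
Let $\op U\subset\op V$ be collections of subsets of $S$ that are closed under passage to subsets. Adding the members of $\op V\smallsetminus\op U$ in order of size shows that
$$\lim{}_{\op V}F\to\lim{}_{\op V}F'\times_{\lim_{\op U}F'}\lim{}_{\op U}F$$
is a finite composite of base changes of the relative matching maps of those members.
\end{rmk}

\subsection{The brane action}

The operations of the operad generated by a tree $T$ are the subtrees of $T$. They form a poset $\Tw(T)$ under inclusion, which is functorial in $T$. Let $\El(T)\subset\Tw(T)$ consist of the edges and the vertices.

\begin{defn}
A functor $X:\Tw(T)\to\Sp$ is \emph{excisive} if
$$X(\omega)\sqcup_{X(a)}X(\omega')\to X(\omega\circ_a\omega')$$
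is an equivalence whenever the root $a$ of $\omega'$ is a leaf of $\omega$. The space of excisive functors is denoted $\Cosp(T)$.
\end{defn}

The poset $\El(\omega\circ_a\omega')$ is the union of $\El(\omega)$ and $\El(\omega')$ along $a$. A functor is therefore excisive if and only if it is left Kan extended from $\El(T)$, and $\Cosp$ satisfies the Segal condition. It is the usual operad of cospans: the colours are spaces, and an operation is a diagram $\coprod_aY_a\to X\leftarrow Y$.

For any operad $\op Q$ put $\Tw(\op Q)=\colim_{T\to\op Q}\Tw(T)$, and call a functor on $\Tw(\op Q)$ excisive if its restriction to each $\Tw(T)$ is so. Then $\Map(\op Q,\Cosp)$ is the space of excisive functors on $\Tw(\op Q)$. The next lemma shows that $\Tw(\op Q)$ is the twisted arrow category studied in \cite{hoang}, \cite{burkin}.

\begin{lem}\label{lem:tw}
The objects of $\Tw(\op Q)$ are the operations of $\op Q$, and the space of morphisms from $\omega$ to $\omega'$ is the space of factorizations $\omega'\simeq\nu\circ_i\omega(\nu_1,\dots,\nu_k)$. In particular:
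\begin{enumerate}
\item $\Tw(E_1)\simeq\Delta$, where an operation of arity $p$ corresponds to the set $[p]$ of its $p+1$ gaps;
\item if $\op Q$ is reduced, with nullary operation $0$, then $\Map(0,x)$ is the fibre of $\op Q(S\sqcup\{*\})\to\op Q(S)$ over $x\in\op Q(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the groupoid of filtered trees $U$ built from a corolla in $p$ steps, each of which grafts a corolla below the root and a corolla onto every leaf of the previous stage. A chain $\omega_0\leq\dots\leq\omega_p$ in $\Tw(T)$ is the same as a map $U\to T$, where $U$ is determined by the chain up to unique isomorphism. The set of $p$-simplices of the nerve of $\Tw(T)$ is thus $\colim_U\Map(U,T)$, and the colimit of these nerves over $T\to\op Q$ is the simplicial space $[p]\mapsto\colim_U\op Q(U)$. Since $\op Q$ satisfies the Segal condition, this is a Segal space, with the stated objects and morphisms. The passage from simplicial spaces to $\infty$-categories preserves colimits and does not change the mapping spaces of a Segal space.
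\end{proof}

\begin{notn}
Let $\op C$ be the full suboperad of $\Alg_{E_0}(\Cosp)$ on the cospans $\emptyset\to*\leftarrow Y$. It is unital. For unital $\op Q$, a map $\op Q\to\op C$ is an excisive functor on $\Tw(\op Q)$ that takes nullary operations to contractible spaces. Forgetting an input in $\op C$ attaches a cone to the corresponding end of a cospan.
\end{notn}

\begin{ex}\label{ex:brane}
For a configuration $x$ of little $n$-cubes, let $R_x\subset I^n$ be the complement of their interiors. As $x$ varies these spaces form a fibration, since they are fibrewise deformation retracts of the complements of the centres. The identity operation gives $\partial I^n$, the nullary operation gives $I^n$, and
$$R_{x\circ_ay}=R_x\cup_{\partial I^n}R_y.$$
For $x\in E_n(T)$, the spaces $R_{x(\omega)}$ form an excisive functor of $\omega\in\Tw(T)$, by means of the affine embeddings between output cubes. This is natural in $T$, so we obtain a map of operads
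$$\beta:E_n\to\op C,$$
the \emph{brane action} of \cite{toen}. For $n=1$ it is the functor $[\bullet]:\Delta\to\Sp$ that takes $[p]$ to its underlying set.
\end{ex}

\begin{rmk}\label{rmk:cone}
When the input $i$ of a cospan in $\op C(S)$ is forgotten, the apex of the new cone is a point of the resulting space. We call it the \emph{cone point}. For $\beta(x)$ it is the centre of the $i$th cube. By the Fadell-Neuwirth fibration, the cone point identifies the fibre of $E_n(S)\to E_n(S\smallsetminus i)$ over $x'$ with $R_{x'}$. In view of Lemma \ref{lem:tw}, the functor $\beta$ is therefore corepresented by $0\in\Tw(E_n)$.
\end{rmk}

\begin{defn}
For $n\geq2$, let $\op D_n\subset\op C$ consist of the colours equivalent to $S^{n-1}$ and the cospans equivalent to some $R_x$.
\end{defn}

A self-equivalence of $\partial I^n$ is homotopic to the identity or to a reflection, and a reflection of $I^n$ carries each $R_x$ to another. Hence $\op D_n$ is closed under composition. It is a family with colours $BG(n)$, and we denote its fibre at $\partial I^n$ by $\op P_n$. By Remark \ref{rmk:fibre} this is the operad described in the introduction. The spaces $\op D_n(S)$ are connected because the spaces $E_n(S)$ are. Reflecting a symmetric configuration shows that $\pi_1\op D_n(S)\to\pi_1BG(n)$ is onto, so the spaces $\op P_n(S)$ are connected too. The brane action lifts to $\beta:E_n\to\op P_n$.

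\begin{thm}\label{thm:artin}
Let $n\geq3$ and $s\geq2$. In arity $s$, the map $E_n\to\Com$ is $\big((s-1)(n-2)+1\big)$-cartesian, and the map $\beta:E_n\to\op P_n$ is $s(n-2)$-cartesian.
\end{thm}

The first assertion is well known. Both are proved in the appendix.

\subsection{The join}

We now relate cospans to the tensor product. The following proposition, also proved in the appendix, is an operadic version of the description of functor categories into spans in \cite{HHLN}.

\begin{prop}\label{prop:bifunctor}
There is a natural functor
$$\Tw(\op Q)\times\Tw(\op Q')\to\Tw(\op Q\otimes\op Q'):(\omega,\omega')\mapsto\omega\otimes\omega'.$$
Restriction along it identifies $\Map(\op Q\otimes\op Q',\Cosp)$ with the space of functors $W:\Tw(\op Q)\times\Tw(\op Q')\to\Sp$ that are excisive in each variable and satisfy the following condition, together with the one obtained by exchanging the variables. If $\omega$ has inputs $a$ and $\omega'$ has output $e'$, then
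\begin{equation}\label{eqn:interchange}
\vcenter{\xymatrix{\coprod_aW(a,e')\ar[r]\ar[d]&\coprod_aW(a,\omega')\ar[d]\\ W(\omega,e')\ar[r]&W(\omega,\omega')}}
\end{equation}
is a pushout.
\end{prop}

\begin{prop}\label{prop:join}
For unital operads $\op Q$ and $\op Q'$, the join defines a natural map
$$\Map(\op Q,\op C)\times\Map(\op Q',\op C)\to\Map(\op Q\otimes\op Q',\op C).$$
It takes the brane actions of $E_n$ and $E_1$ to that of $E_{n+1}$.
\end{prop}

\begin{proof}
Given $X$ and $X'$, put $W(\omega,\omega')=X(\omega)*X'(\omega')$. The join preserves pushouts in each variable, so $W$ is excisive in each variable, and it is contractible when either operation is nullary. Composing $\omega$ with nullary operations shows that attaching cones to all the $X(a)$ turns $X(\omega)$ into a contractible space. Multiplying this pushout by a space $L$ and substituting into $X(\omega)*L=X(\omega)\sqcup_{X(\omega)\times L}L$, we obtain
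$$X(\omega)*L\simeq X(\omega)\sqcup_{\coprod_aX(a)}\coprod_a\big(X(a)*L\big),$$
naturally in $L$. Applied to the map $X'(e')\to X'(\omega')$, this shows that (\ref{eqn:interchange}) is a pushout. The other condition follows by symmetry.

For little cubes we have $R_{x\otimes y}=(R_x\times I)\cup(I^n\times R_y)$, and the two parts meet in $R_x\times R_y$. Collapsing the factors $I$ and $I^n$ identifies this union with $R_x*R_y$, naturally in $x$ and $y$.
\end{proof}

Joining with the brane action of $E_1$ thus gives a map $J:\op C\to\Lo\op C$, with $J(X)=X*[\bullet]$. For each closed tree $T$ and $n\geq2$, the space $\op D_n(T)$ is connected and receives a map from $E_n(T)$. Hence $J$ restricts to the lower map in a commutative square
\begin{equation}\label{eqn:square}
\vcenter{\xymatrix{E_n\ar[r]\ar[d]_\beta&\Lo E_{n+1}\ar[d]^{\Lo\beta}\\ \op D_n\ar[r]^-J&\Lo\op D_{n+1},}}
\end{equation}
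whose upper map is given by additivity.

\begin{notn}
For a space $K$ put $K^\wedge=\Tot(K*[\bullet])$.
\end{notn}

If $K$ is connected, then $K\to K^\wedge$ is the Bousfield-Kan completion $K\to\Z_\infty K$, by a theorem of Hopkins \cite{hopkins}, \cite{goerss}; see also \cite{eldred}. It is therefore an equivalence if $K$ is nilpotent. If $K$ is a finite wedge of circles with fundamental group $F$, then $K^\wedge$ is aspherical, and its fundamental group is the pronilpotent completion $\widehat F$ \cite[IV.5]{BK}.

\begin{prop}\label{prop:mono}
For functors $X,X':\Tw(T)\to\Sp$ there is a natural equivalence
$$\Map\big(X*[\bullet],X'*[\bullet]\big)\simeq\Map\big(X,(X')^\wedge\big).$$
The map $J:\op D_n\to\Lo\op D_{n+1}$ is a monomorphism on every closed tree if $n\geq3$, and on colours if $n=2$.
\end{prop}

\begin{proof}
The functor $X*[\bullet]$ is the pushout of $X\leftarrow X\times[\bullet]\to[\bullet]$. The functor $[\bullet]$ is corepresented by $[0]$, and $X'*[0]$ is contractible. The spaces of maps from $[\bullet]$ and from $X\times[\bullet]$ to $X'*[\bullet]$ are therefore contractible. What remains is the space of maps from $X$, constant in the cosimplicial direction, and this is $\Map(X,(X')^\wedge)$.

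It follows that $X\mapsto X*[\bullet]$ is fully faithful on functors whose values are connected and nilpotent. The last assertion now follows from Proposition \ref{prop:bifunctor}.
\end{proof}

\section{Centralizers of little cubes}

\subsection{The main theorems}

Our first theorem says that the operads $\op D_n$ form an $\Omega$-spectrum with respect to the tensor product with $E_1$.

\begin{thm}\label{thm:omega}
The map $J:\op D_c\to\Lo\op D_{c+1}$ is an equivalence for $c\geq3$. For $c=2$ it is an equivalence on colours, and the fibre of the family $\Lo\op D_3$ is $K(\Gamma_k,1)$ in arity $k$. The induced homomorphism $\pi_1E_2(k)\to\Gamma_k$ is Artin's representation.
\end{thm}

\begin{notn}
For $c\geq2$, the family $\Lo\op D_{c+1}$ thus has colours $BG(c)$. We denote its fibre by $\widehat{\op P}_c$, so that $\widehat{\op P}_c\simeq\op P_c$ if $c\geq3$. Its pullback along $G(n)/G(c)\to BG(c)$ is denoted $G(n)\times_{G(c)}\widehat{\op P}_c$, and similarly with $G$ in place of $G(n)$.
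\end{notn}

\begin{thm}\label{thm:main}
Let $m\geq1$, $c\geq2$ and $n=m+c$. There is a map of families
$$\theta:\Alg_{E_m}(E_n)\to G(n)\times_{G(c)}\widehat{\op P}_c$$
such that
\begin{enumerate}
\item $\Map(E_m,E_n)\to G(n)/G(c)$ is $(m+2c-3)$-connected;
\item $\op Z_{m,n}(k)\to\widehat{\op P}_c(k)$ is $(m+2c-4)$-connected for all $k$;
\item the composite $E_c\to\op Z_{m,n}\to\widehat{\op P}_c$ is the brane action, followed by the map $\op P_c\to\widehat{\op P}_c$ induced by $J$.
\end{enumerate}
\end{thm}

To prove these theorems, we first determine how much connectivity is lost on applying $\Alg_{E_m}(-)$.

\begin{notn}
For unital operads, $\Map_k$ denotes the space of maps between their restrictions to closed trees whose vertices have at most $k$ inputs.
\end{notn}

\begin{lem}\label{lem:obstruction}
Let $\op Q\to\op Q'$ be a map of families that is $r$-connected on colours and $\big(r+(s-1)m-1\big)$-cartesian in each arity $s\geq2$. Then $\Map(E_m,\op Q)\to\Map(E_m,\op Q')$ is $r$-connected. For reduced operads the same holds for $\Map_k$, and only the arities $s\leq k$ matter.
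\end{lem}

\begin{proof}
Pulling $\op Q'$ back to the colours of $\op Q$ and passing to fibres, we may assume that both operads are reduced. We use the following results of \cite{GW}; see also \cite[Section 2.2]{KK-pont}. The space $\Map(E_m,\op Q)$ is the limit of the spaces $\Map_s(E_m,\op Q)$, and $\Map_1(E_m,\op Q)$ is contractible. The fibres of $\Map_s(E_m,\op Q)\to\Map_{s-1}(E_m,\op Q)$ are, naturally in $\op Q$, the spaces of $\Sigma_s$-equivariant lifts in squares
$$\xymatrix{\partial F\ar[r]\ar[d]&\op Q(s)\ar[d]\\ F\ar[r]&M_s\op Q.}$$
Here $F$ is the Fulton-MacPherson model of $E_m(s)$, a compact manifold of dimension $(s-1)m-1$ with a free action of $\Sigma_s$.

Consequently the fibres of
$$\Map_s(E_m,\op Q)\to\Map_s(E_m,\op Q')\times_{\Map_{s-1}(E_m,\op Q')}\Map_{s-1}(E_m,\op Q)$$
are spaces of equivariant lifts of $F$ along the relative matching map, prescribed on $\partial F$. They are $(r-1)$-connected by obstruction theory. The map in question is thus the composite of a tower of $r$-connected maps, and so is $r$-connected.
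\end{proof}

\begin{prop}\label{prop:loops}
Let $\op P\to\op P'$ be a map of reduced operads that is $r_s$-cartesian in each arity $s\geq2$, where $r_2\leq r_3\leq\cdots$. Suppose that $r\leq r_s-(s-1)m$ for all $s\geq2$. Then $\Alg_{E_m}(\op P)\to\Alg_{E_m}(\op P')$ is $(r+1)$-connected on colours and $r$-connected on fibres in each arity.
\end{prop}

\begin{proof}
The statement about colours is Lemma \ref{lem:obstruction}. Fix a finite set $K$ with $k$ elements, and consider the families
$$\op Q=\Alg_{\overline C_K}(\op P)\quad\text{and}\quad\op Q'=\Alg_{\overline C_K}(\op P')\times_{(\op P')^{k+1}}\op P^{k+1},$$
where the fibre product is formed by evaluating on the $k+1$ edges of $\overline C_K$. On colours, $\op Q\to\op Q'$ is the map $\op P(K)\to\op P'(K)$, which is $r_2$-connected by Remark \ref{rmk:reedy}. We claim that it is $(r_s-1)$-cartesian in each arity $s\geq2$.

Let $|S|=s$ and $U\subset S$. The operad $C_U\otimes C_K$ is the union of two shuffles along the corolla $C_{U\times K}$. Passing to closures, we find that $\op Q(U)$ is, naturally in $U$, the equalizer of the two composition maps
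$$A(U)=\op P(U)^{k+1}\times\op P(K)^U\times\op P(K)\rightrightarrows\op P(U\times K).$$
Likewise $\op Q'(U)$ is the equalizer of
$$A'(U)=\op P(U)^{k+1}\times\op P'(K)^U\times\op P'(K)\rightrightarrows\op P'(U\times K).$$
Factor $\op Q(U)\to\op Q'(U)$ through the equalizer of $A(U)\rightrightarrows\op P'(U\times K)$. The second factor is a base change of $A\to A'$. Its relative matching map is an equivalence, since cubes of the form $U\mapsto Y^U\times Y$ are cartesian when $s\geq2$. The first factor is a base change of the diagonal of the map of cubes
$$\op P(U\times K)\to\op P'(U\times K).$$
Apply Remark \ref{rmk:reedy} to the subsets of $S\times K$, with $\op U$ consisting of those that do not surject onto $S$. The remaining subsets have at least $s$ elements, so this map of cubes is $r_s$-cartesian. The relative matching map of its diagonal is the diagonal of its relative matching map, which is $(r_s-1)$-connected. This proves the claim.

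By Lemma \ref{lem:obstruction}, $\Map(E_m,\op Q)\to\Map(E_m,\op Q')$ is $r$-connected. Write $B=\Map(E_m,\op P)$ and $B'=\Map(E_m,\op P')$. By the symmetry of the tensor product, this map is
$$\Alg_{E_m}(\op P)(K)\to\Alg_{E_m}(\op P')(K)\times_{(B')^{k+1}}B^{k+1}.$$
The projection from its target to $\Alg_{E_m}(\op P')(K)\times_{B'}B$, which retains only the output colour, is a base change of $B^k\to(B')^k$. The composite is therefore $r$-connected, and we conclude by passing to fibres over $B$.
\end{proof}

\begin{cor}\label{cor:loops}
Let $m\geq1$, $c\geq2$ and $n=m+c$. The map $\Lo^m\beta:\Lo^mE_n\to\Lo^m\op P_n$ is $(m+2c-3)$-connected on colours and $(m+2c-4)$-connected on fibres. Moreover $(\Lo^m\op D_n)(T)$ is connected for every closed tree $T$.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:artin} with Proposition \ref{prop:loops}. For $\beta$ we have
$$r_s-(s-1)m=s(c-2)+m\geq m+2c-4,$$
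which gives the first assertion. For $E_n\to\Com$ we have $r_s-(s-1)m=(s-1)(c-2)+1\geq1$, so the colours and the fibres of $\Lo^mE_n$ are connected. Since $m+2c-4\geq1$, the same is true of $\Lo^m\op P_n$. By (\ref{eqn:fibre}) and the connectedness of $BG(n)$, it is also true of $\Lo^m\op D_n$. The Segal condition now gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:omega}]
A monomorphism from a nonempty space to a connected space is an equivalence. Proposition \ref{prop:mono} and Corollary \ref{cor:loops} therefore prove the statements about $J$, and show that $\widehat{\op P}_2(k)$ is connected.

To compute its loop space, let $X=\beta(x)$ for some $x\in E_2(k)$, viewed as a functor on $\Tw(\overline C_k)$. The group $F=\pi_1R_x$ is free on classes $\xi_1,\dots,\xi_k$ of loops around the holes, and the outer boundary represents $\xi_1\cdots\xi_k$. Let $D(k)$ be as in Remark \ref{rmk:fibre}, for the family $\Lo\op D_3$. By Proposition \ref{prop:bifunctor}, the loop space of $D(k)$ at $J(X)$ is the space of automorphisms of $X*[\bullet]$ that are the identity over the edges of $\overline C_k$.

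Every endomorphism with this property is an automorphism. Indeed, for $p\geq1$ the space $R_x*[p]$ is simply connected, and its homology is generated by the images of the spaces $X(a)*[p]$; the other subtrees are handled by excision. Now $X$ is left Kan extended from $\El(\overline C_k)$, and $X^\wedge$ is contractible on the nullary vertices. By Proposition \ref{prop:mono}, $\Omega D(k)$ is thus the space of maps
$$R_x\to R_x^\wedge=K(\widehat F,1)$$
that extend the canonical map on the boundary. Since $R_x$ is obtained from its boundary by attaching $k$ arcs and one $2$-cell, this space is equivalent to the set of tuples $(u_1,\dots,u_k)\in\widehat F^k$ such that
$$u_1\xi_1u_1^{-1}\cdots u_k\xi_ku_k^{-1}=\xi_1\cdots\xi_k.$$
The $i$th map to $\Omega D(1)=\Z$ records the exponent sum of $\xi_i$ in $u_i$. By Remark \ref{rmk:fibre}, $\widehat{\op P}_2(k)$ is aspherical, and its fundamental group consists of the tuples for which these exponent sums vanish.

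Applying $\Tot$ gives a homomorphism from this group to $\Aut(\widehat F)$, under which a tuple acts by $\xi_i\mapsto u_i\xi_iu_i^{-1}$. An endomorphism of $\widehat F$ is determined by its values on the $\xi_i$, since $\widehat F$ and $F$ have the same lower central quotients \cite[Section 13]{bousfield}. The centralizer of $\xi_i$ in $\widehat F$ is generated by $\xi_i$, as one sees from the associated free Lie ring. The homomorphism is therefore an isomorphism onto $\Gamma_k$. By (\ref{eqn:square}), a pure braid acts through its monodromy on $R_x$, which is Artin's representation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:omega}, iterating $J$ gives an equivalence
$$\Lo\op D_{c+1}\to\Lo^2\op D_{c+2}\to\dots\to\Lo^m\op D_n.$$
Under this equivalence, the map that takes a colour of $\Lo^m\op D_n$ to its underlying space becomes the map $BG(c)\to BG(n)$ given by the $m$-fold join with $S^0$. Thus (\ref{eqn:fibre}) identifies $\Lo^m\op P_n$ with $G(n)\times_{G(c)}\widehat{\op P}_c$. Put $\theta=\Lo^m\beta$. Assertions (1) and (2) are Corollary \ref{cor:loops}, and (3) follows by iterating the square (\ref{eqn:square}).
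\end{proof}

\subsection{Stabilization and codimension two}

The additivity maps $E_n\to\Lo E_{n+1}$ arrange the operads $\Lo^mE_{m+c}$ in a sequence.

\begin{cor}\label{cor:stable}
For every $c\geq2$ there is an equivalence of operads
$$\colim_m\Alg_{E_m}(E_{m+c})\simeq G\times_{G(c)}\widehat{\op P}_c.$$
If $\op O$ is a reduced operad that is a compact object of the $\infty$-category of operads, then
$$\colim_m\Map(\op O\otimes E_m,E_c\otimes E_m)\simeq G\times_{G(c)}\Map(\op O,\widehat{\op P}_c).$$
\end{cor}

\begin{proof}
The map $J:\op D_n\to\Lo\op D_{n+1}$ covers the suspension $BG(n)\to BG(n+1)$. It therefore induces a map $\op P_n\to\Lo\op P_{n+1}$, which by (\ref{eqn:square}) is compatible with $E_n\to\Lo E_{n+1}$. Hence the maps $\theta$ form a map of sequences, whose target is obtained by pulling back $\Lo\op D_{c+1}$ to the spaces $G(m+c)/G(c)$. Filtered colimits of operads are computed tree by tree, and the connectivity of $\theta$ tends to infinity. This gives the first equivalence. The second follows by mapping $\op O$ into it.
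\end{proof}

\begin{cor}\label{cor:two}
The map $\Map(E_m,E_{m+2})\to G(m+2)/O(2)$ is $(m+1)$-connected, and
$$\pi_i\Map(E_m,E_{m+2})\cong\pi_i^s\quad\text{for }3\leq i\leq m-1.$$
If $m\geq2$, then $\pi_1\op Z_{m,m+2}(k)\cong\Gamma_k$, and $\pi_i\op Z_{m,m+2}(k)=0$ for $2\leq i\leq m-1$. On fundamental groups, $E_2\to\op Z_{m,m+2}$ is Artin's representation.
\end{cor}

\begin{proof}
Take $c=2$ in Theorem \ref{thm:main}, and use Theorem \ref{thm:omega}. We have $G(2)\simeq O(2)$, and $\pi_iG(n)\cong\pi_i^s$ for $1\leq i\leq n-3$ by the Freudenthal suspension theorem.
\end{proof}

\section{Codimension zero}

When $m=n$, the estimate of Lemma \ref{lem:obstruction} deteriorates as the arity grows, and we obtain information only about truncations. The additional tool is that the brane action is corepresentable, and hence invariant under automorphisms.

\begin{notn}
Let $A_k(d)=\Aut(E_d^{\leq k})$ consist of the invertible components of $\Map_k(E_d,E_d)$. For $k\geq2$, the action on $E_d(2)\simeq S^{d-1}$ defines a homomorphism $A_k(d)\to G(d)$.
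\end{notn}

The right Kan extension of the $k$-truncation of $E_d$ to all closed trees is again an operad \cite{DL}, which we denote $\op E_{d,k}$. It is reduced, it agrees with $E_d$ in arities at most $k$, and its automorphism space is $A_k(d)$.

\begin{thm}\label{thm:zero}
For $d\geq3$ and $k\geq2$, the restriction map factors as $A_{k+1}(d)\to B\to A_k(d)$, where the composite $B\to A_k(d)\to G(d)$ is $(d-2k+1)$-connected.
\end{thm}

\begin{proof}
Let $B$ be the fibre over $\beta$ of the composite
$$\Map_k(E_d,E_d)\to\Map_k(E_d,\op P_d)\to\Map_k(E_d,\op D_d).$$
The second map has fibre $G(d)$. The first is $(d-2k+1)$-connected by Theorem \ref{thm:artin} and Lemma \ref{lem:obstruction}. We thus obtain a $(d-2k+1)$-connected map $B\to G(d)$. It sends a map $f$, together with an equivalence $h:\beta\simeq\beta f$, to the self-equivalence $h_0$ of the colour $\partial I^d$ induced by $h$.

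For any map $\varphi:E_d\to\op D_d$ of $k$-truncations, with colour $Y$, the cone point of Remark \ref{rmk:cone} defines a map $\kappa_\varphi:E_d(2)\to Y$, naturally in $\varphi$. The map $\kappa_\beta$ is an equivalence, and $h$ provides a homotopy $h_0\kappa_\beta\simeq\kappa_{\beta f}=\kappa_\beta f(2)$. Hence $B\to G(d)$ is the action on $E_d(2)$, and $f(2)$ is an equivalence. The spaces $E_d(s)$ are simply connected, and their cohomology is generated by classes pulled back from arity $2$. It follows that $f$ is an equivalence, so $B$ maps to $A_k(d)$.

It remains to show that $A_{k+1}(d)\to\Map_k(E_d,\op D_d)$ is nullhomotopic. Let $\op E=\op E_{d,k+1}$, and let $X$ be the functor on $\Tw(\op E)$ corepresented by the nullary operation. It is coherently invariant under $\Aut(\op E)=A_{k+1}(d)$. By Lemma \ref{lem:tw} and Remark \ref{rmk:cone}, it agrees with the brane action on operations of arity at most $k$.

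Let $T$ be a closed tree whose vertices have at most $k$ inputs, and let $\Tw_k(T)$ be the poset of subtrees with at most $k$ leaves. Every $\omega\in\Tw_k(T)$ with more than one vertex is a composite of two smaller members of $\Tw_k(T)$. If $\omega$ has fewer than $k$ leaves, cut it at any inner edge. If it has $k$ leaves, they cannot all be inputs of the root vertex, so we may cut at an inner edge that lies between a leaf and the root. Consequently a functor on $\Tw_k(T)$ that is excisive for the composites within $\Tw_k(T)$ is left Kan extended from $\El(T)$, and so extends uniquely to an excisive functor on $\Tw(T)$.

The restrictions of $X$ to the posets $\Tw_k(T)$ therefore define a map of $k$-truncations $\op E\to\op D_d$. This map is $\beta$, and it is coherently invariant under $A_{k+1}(d)$. The invariance is the required nullhomotopy.
\end{proof}

If a map of unital operads is an equivalence in arities at most $k$, then so is its tensor product with $E_1$ \cite[Section 2]{KK-pont}. Tensoring with $E_1$ thus defines homomorphisms $A_k(d)\to A_k(d+1)$, compatibly with restriction.

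\begin{cor}\label{cor:zero}
The action on binary operations induces an equivalence
$$\lim_k\colim_dB\Aut(E_d^{\leq k})\simeq BG.$$
\end{cor}

\begin{proof}
Let $\op P$ be reduced, $p\in\op P(2)$ and $p'\in E_1(2)$. The restriction of $p\otimes p'$ to the inputs $(1,1)$ and $(2,2)$ is canonically homotopic both to $p$ and to $p'$. This gives a natural map $\op P(2)*E_1(2)\to(\op P\otimes E_1)(2)$. For $\op P=E_d$ it is the standard equivalence $S^{d-1}*S^0\to S^d$. The maps $A_k(d)\to A_k(d+1)$ therefore cover the suspension $G(d)\to G(d+1)$.

Put $A_k=\colim_dA_k(d)$. By Theorem \ref{thm:zero}, $\pi_iA_k\to\pi_iG$ is onto for all $i\geq0$, and the kernel of $\pi_iA_{k+1}\to\pi_iG$ maps to zero in $\pi_iA_k$. Each tower $\{\pi_iBA_k\}_k$ is thus pro-isomorphic to $\pi_iBG$, and the Milnor sequence gives the result.
\end{proof}

\appendix

\section{Proofs of Proposition \ref{prop:bifunctor} and Theorem \ref{thm:artin}}

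\subsection{Cospans and tensor products of trees}

\begin{proof}[Proof of Proposition \ref{prop:bifunctor}]
Every operad is the colimit of the trees that map to it, and the tensor product preserves colimits in each variable. It therefore suffices to treat trees $T$ and $T'$, naturally in both.

The operad $T\otimes T'$ has at most one operation with given inputs and output, and any two inputs of an operation are incomparable in at least one coordinate. A factorization as in Lemma \ref{lem:tw} is therefore unique if it exists, and $\Tw(T\otimes T')$ is equivalent to a poset. By the interchange law, $(\omega,\omega')\mapsto\omega\otimes\omega'$ is order preserving. This is the required natural functor.

Let $X$ be excisive on $\Tw(T\otimes T')$, and let $W$ be its restriction. The square (\ref{eqn:interchange}) is a pushout because $\omega\otimes\omega'$ is the composite of $\omega\otimes e'$ with the operations $a\otimes\omega'$. To see that $W$ is excisive in the first variable, consider a composite $\omega\circ_a\eta$ in $T$. Let $\nu$ be the composite of $\omega\otimes e'$ with the operations $b\otimes\omega'$, for all inputs $b\neq a$ of $\omega$. In the diagram
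$$\xymatrix{W(a,e')\ar[r]\ar[d]&W(a,\omega')\ar[r]\ar[d]&W(\eta,\omega')\ar[d]\\ X(\nu)\ar[r]&W(\omega,\omega')\ar[r]&W(\omega\circ_a\eta,\omega')}$$
the left square and the outer rectangle are pushouts, so the right square is one as well. The second variable is treated symmetrically.

Let $N(T,T')$ be the space of functors that are excisive in each variable and satisfy the two interchange conditions for pairs of \emph{vertices}. It is now enough to prove that $\Map(T\otimes T',\Cosp)\to N(T,T')$ is an equivalence. A functor is excisive in each variable exactly when it is left Kan extended from $\El(T)\times\El(T')$. Both sides therefore satisfy the Segal condition in each variable, and we may assume that $T$ and $T'$ are edges or corollas. The case of an edge is trivial.

Let $T$ and $T'$ be corollas, with vertices $v,v'$, leaves $a,a'$ and roots $e,e'$. Then $T\otimes T'$ is the pushout of two shuffles $T_1$ and $T_2$ along the corolla with leaves $(a,a')$ and root $(e,e')$. The tree $T_1$ has the vertices $(v,e')$ and $(a,v')$, and $T_2$ has the vertices $(e,v')$ and $(v,a')$. A map $T\otimes T'\to\Cosp$ thus consists of diagrams on $\El(T_1)$ and $\El(T_2)$ that agree on the discrete set $O$ of outer edges, together with an equivalence of their colimits under $O$.

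On the other hand, $\El(T)\times\El(T')$ is obtained from $\El(T_1)\cup_O\El(T_2)$ by adjoining the greatest element $(v,v')$. The two interchange conditions say that $W(v,v')$ is the colimit over $\El(T_1)$ and also the colimit over $\El(T_2)$. The two sets of data are the same.
\end{proof}

\subsection{Homotopy automorphisms of perforated cubes}

Fix $n\geq3$ and $S=\{1,\dots,s\}$ with $s\geq2$, and put $q=n-2$. We write $tF$ for the total fibre of a pointed cube $F$, that is, the fibre of $F(S)\to M_SF$.

\begin{notn}
Let $x\in E_n(S)$ be a row of small disjoint cubes in the interior of $I^n$. For $U\subset S$, let $X_U=R_{x|U}$, so that $X_U\subset X_{U'}$ if $U'\subset U$. Join the holes to a base point on the outer boundary by straight arcs. The space $X_U$ is obtained from its boundary and the arcs indexed by $U$ by attaching one $n$-cell. Let $\xi_i\in\pi_{q+1}(X_S)$ be the class of the boundary of the $i$th hole.
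\end{notn}

The space $X_U$ is a wedge of spheres, indexed by $U$. By Hilton's theorem \cite{hilton},
$$\pi_j(X_U)=\bigoplus_ww\circ\pi_j(S^{|w|q+1}),$$
where $w$ runs over the basic Whitehead products in the $\xi_i$ with $i\in U$, and $|w|$ is the length of $w$. Filling in the $i$th hole is the projection that kills the summands involving $\xi_i$.

For $V\subset S$, let $N_j(V)\subset\pi_j(X_S)$ be the sum of the summands that involve every $\xi_i$ with $i\in V$. Let $W$ be the total fibre of the cube $U\mapsto X_U$, and let $W_i$ be the total fibre of its face on the subsets that contain $i$. Since the maps in these cubes induce projections onto summands,
$$\pi_j(W)=N_j(S)\quad\text{and}\quad\pi_j(W_i)=N_j(S\smallsetminus i).$$

\begin{lem}\label{lem:bracket}
For any choice of signs, consider
$$\partial:\bigoplus_{i\in S}N_j(S\smallsetminus i)\to N_{j+q}(S):(u_i)\mapsto\sum_i\pm[\xi_i,u_i].$$
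If $j\leq sq$, then the restriction of $\partial$ to the summands with $i\neq1$ is an isomorphism. If $j=sq+1$, then $\partial$ is onto.
\end{lem}

\begin{proof}
Let $L(V)$ be the group generated by the Whitehead products in which each $\xi_i$ with $i\in V$ occurs once and no others occur. It is the multilinear part of a free graded Lie ring. If $1\in V$, it has a basis consisting of the products $[\xi_{i_1},[\xi_{i_2},\dots[\xi_{i_r},\xi_1]\dots]]$. Hence
\begin{equation}\label{eqn:lie}
\bigoplus_{i\neq1}L(S\smallsetminus i)\to L(S):(w_i)\mapsto\sum_i\pm[\xi_i,w_i]
\end{equation}
is an isomorphism.

Put $a=(s-1)q+1$, and suppose that $j\leq sq$. Then $j\leq2a-2$, so every $\alpha\in\pi_j(S^a)$ is a suspension, and $\Sigma^q:\pi_j(S^a)\to\pi_{j+q}(S^{a+q})$ is an isomorphism. In these degrees only the shortest basic products contribute, so that
$$N_j(S\smallsetminus i)=L(S\smallsetminus i)\otimes\pi_j(S^a)\quad\text{and}\quad N_{j+q}(S)=L(S)\otimes\pi_{j+q}(S^{a+q}).$$
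Since $\alpha$ is a suspension,
\begin{equation}\label{eqn:BB}
[\xi_i,w\circ\alpha]=\pm[\xi_i,w]\circ\Sigma^q\alpha.
\end{equation}
The first assertion now follows from (\ref{eqn:lie}).

Let $j=sq+1$. The group $N_{j+q}(S)$ is generated by $L(S)\otimes\pi_{j+q}(S^{a+q})$ and the subgroup $\Lambda$ spanned by the products of length $s+1$ that involve every $\xi_i$. By the Jacobi identity, such a product is a combination of terms $[\xi_i,u]$ with $u\in N_j(S\smallsetminus i)$. The image of $\partial$ therefore contains $\Lambda$.

If $s\geq3$, then still $j\leq2a-2$, and (\ref{eqn:BB}) holds. If $s=2$, then by the formula of Barcus and Barratt \cite[Section 7]{BB} the two sides of (\ref{eqn:BB}) differ by an integer multiple of $[[\xi_i,w],w]$, which lies in $\Lambda$. In both cases $\Sigma^q$ is onto, since $j\leq2a-1$. By (\ref{eqn:lie}), $\partial$ is onto modulo $\Lambda$.
\end{proof}

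\begin{proof}[Proof of Theorem \ref{thm:artin}]
We base all cubes at $x$ or $\beta(x)$. Forgetting the first input identifies $tE_n$ with the total fibre of the cube $U\mapsto X_U$ on the subsets of $S\smallsetminus1$. Hence $tE_n$ is $(s-1)q$-connected, $\pi_j(tE_n)$ is a direct summand of $\pi_j(X_{S\smallsetminus1})$, and
\begin{equation}\label{eqn:tE}
\pi_j(tE_n)\cong N_j(S\smallsetminus1)\quad\text{for }j\leq sq.
\end{equation}
By induction on $s$ and Remark \ref{rmk:reedy}, $M_SE_n$ is simply connected. This proves the first assertion of the theorem.

We next compute the homotopy groups of $t\op P_n$. The constant cube $BG(n)$ and the cube $U\mapsto BG(n)^U\times BG(n)$ are cartesian. Thus $t\op P_n\simeq t\op D_n$, and this total fibre does not change if we fix the colours of all inputs and of the output. It follows that $\Omega t\op P_n$ is the total fibre of the cube $U\mapsto\Aut_\partial(X_U)$, whose maps extend a self-equivalence by the identity over the holes that are filled in. It is therefore a union of components of $tH$, where $H(U)$ is the space of all self-maps of $X_U$ that fix the boundary.

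Restricting a self-map to the arcs gives a fibre sequence of cubes
$$\Omega^nX_U\to H(U)\to\prod_{i\in U}\Omega X_U,$$
in which the fibre is represented by the maps supported in a fixed small ball that misses the arcs. On total fibres we obtain
$$\Omega^nW\to tH\to\prod_{i\in S}\Omega W_i.$$

To identify the connecting homomorphism, observe that $H(S)$ is the fibre of the map $(\Omega X_S)^S\to\Omega^{n-1}X_S$ that evaluates the attaching map of the $n$-cell. Up to translation by the outer sphere, this map sends $(\gamma_i)$ to the sum of the spheres $\xi_i$ transported along the loops $\gamma_i$. The map $\gamma\mapsto\gamma\cdot\xi_i$ is the connecting map of the evaluation fibration $\Map(S^{n-1},X_S)\to X_S$. It induces $\pm[\xi_i,-]$ on homotopy groups, by \cite[Theorem 3.2]{whitehead}. Since the homotopy groups of $W$ and $W_i$ inject into those of $X_S$, we get exact sequences
$$\bigoplus_iN_{j+1}(S\smallsetminus i)\xrightarrow{\partial}N_{j+1+q}(S)\to\pi_{j-1}(tH)\to\bigoplus_iN_j(S\smallsetminus i)\xrightarrow{\partial}N_{j+q}(S),$$
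with $\partial$ as in Lemma \ref{lem:bracket}.

For $1\leq j\leq sq$, the lemma shows that the first map is onto and that the kernel of the last map is isomorphic to $N_j(S\smallsetminus1)$. Taking $j=1$, we see that $tH$ is connected, so $\Omega t\op P_n\simeq tH$. Together with (\ref{eqn:tE}), this gives abstract isomorphisms
\begin{equation}\label{eqn:abstract}
\pi_j(t\op P_n)\cong\pi_j(tE_n)\quad\text{for }1\leq j\leq sq.
\end{equation}
These groups are finitely generated and abelian, and they vanish for $j=1$.

By Remark \ref{rmk:cone}, the map from the fibre $X_{S\smallsetminus1}$ of $E_n(S)\to E_n(S\smallsetminus1)$ to the fibre of $\op P_n(S)\to\op P_n(S\smallsetminus1)$ has a left inverse, given by the cone point. Since $\pi_j(tE_n)$ is a direct summand of $\pi_j(X_{S\smallsetminus1})$, the homomorphism $\beta_*:\pi_j(tE_n)\to\pi_j(t\op P_n)$ is split injective. A split injection between isomorphic finitely generated abelian groups is an isomorphism. By (\ref{eqn:abstract}), $\beta_*$ is thus an isomorphism for $1\leq j\leq sq$.

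Finally, $t\op P_n$ is connected, and hence simply connected. Indeed, by induction on $s$ and Remark \ref{rmk:reedy}, the space $M_S\op P_n$ is simply connected, while $\op P_n(S)$ is connected. The map $tE_n\to t\op P_n$ is therefore $sq$-connected. It is the map on fibres induced by
$$E_n(S)\to\op P_n(S)\times_{M_S\op P_n}M_SE_n$$
over the connected space $M_SE_n$, so this relative matching map is $sq$-connected as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} W.~D. Barcus and M.~G. Barratt, \emph{On the homotopy classification of the extensions of a fixed map}, Trans. Amer. Math. Soc. \textbf{88} (1958).

\bibitem{BW-config} P.~Boavida de Brito and M.~Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. \textbf{11} (2018).

\bibitem{BW-torus} P.~Boavida de Brito and M.~Weiss, \emph{The torus trick for configuration categories}, arXiv:2401.00799.

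\bibitem{bousfield} A.~K. Bousfield, \emph{Homological localization towers for groups and $\Pi$-modules}, Mem. Amer. Math. Soc. \textbf{186} (1977).

\bibitem{BK} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{burkin} S.~Burkin, \emph{Twisted arrow categories, operads and Segal conditions}, Theory Appl. Categ. \textbf{38} (2022).

\bibitem{CM} D.-C. Cisinski and I.~Moerdijk, \emph{Dendroidal Segal spaces and $\infty$-operads}, and \emph{Dendroidal sets and simplicial operads}, J. Topol. \textbf{6} (2013).

\bibitem{DL} A.~Dubey and Y.~L. Liu, \emph{Unital $k$-restricted infinity-operads}, preprint, 2024.

\bibitem{ducoulombier} J.~Ducoulombier, \emph{Delooping of high-dimensional spaces of string links}, preprint, 2018.

\bibitem{DT} J.~Ducoulombier and V.~Turchin, \emph{Delooping the functor calculus tower}, arXiv:1708.02203.

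\bibitem{dunn} G.~Dunn, \emph{Tensor product of operads and iterated loop spaces}, J. Pure Appl. Algebra \textbf{50} (1988).

\bibitem{DH-knots} W.~Dwyer and K.~Hess, \emph{Long knots and maps between operads}, Geom. Topol. \textbf{16} (2012).

\bibitem{DH} W.~Dwyer and K.~Hess, \emph{The Boardman-Vogt tensor product of operadic bimodules}, arXiv:1302.3711.

\bibitem{eldred} R.~Eldred, \emph{Cosimplicial models for the limit of the Goodwillie tower}, arXiv:1108.0114.

\bibitem{FTW} B.~Fresse, V.~Turchin and T.~Willwacher, \emph{The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.

\bibitem{goerss} P.~Goerss, \emph{Barratt's desuspension spectral sequence and the Lie ring analyzer}, Quart. J. Math. \textbf{44} (1993).

\bibitem{GW} F.~G\"oppl and M.~Weiss, \emph{A spectral sequence for spaces of maps between operads}, arXiv:1810.05589.

\bibitem{HL} N.~Habegger and X.-S. Lin, \emph{On link concordance and Milnor's $\bar\mu$ invariants}, Bull. London Math. Soc. \textbf{30} (1998).

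\bibitem{HHLN} R.~Haugseng, F.~Hebestreit, S.~Linskens and J.~Nuiten, \emph{Two-variable fibrations, factorisation systems and $\infty$-categories of spans}, Forum Math. Sigma \textbf{11} (2023).

\bibitem{HeM} G.~Heuts and I.~Moerdijk, \emph{Simplicial and dendroidal homotopy theory}, Springer, 2022.

\bibitem{hilton} P.~J. Hilton, \emph{On the homotopy groups of the union of spheres}, J. London Math. Soc. \textbf{30} (1955).

\bibitem{HM} V.~Hinich and I.~Moerdijk, \emph{On the equivalence of Lurie's $\infty$-operads and dendroidal $\infty$-operads}, J. Topol. \textbf{17} (2024).

\bibitem{hoang} T.~Hoang, \emph{Quillen cohomology of enriched operads}, preprint, 2020.

\bibitem{hopkins} M.~J. Hopkins, \emph{Formulations of cocategory and the iterated suspension}, Ast\'erisque \textbf{113--114} (1984).

\bibitem{KK-disc} M.~Krannich and A.~Kupers, \emph{The Disc-structure space}, arXiv:2205.01755.

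\bibitem{KK-pont} M.~Krannich and A.~Kupers, \emph{Pontryagin-Weiss classes and a rational decomposition of spaces of homeomorphisms}, arXiv:2504.20265.

\bibitem{lashof} R.~Lashof, \emph{Embedding spaces}, Illinois J. Math. \textbf{20} (1976).

\bibitem{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{MR} E.~Mann and M.~Robalo, \emph{Brane actions, categorification of Gromov-Witten theory and quantum K-theory}, arXiv:1505.02964.

\bibitem{millett} K.~C. Millett, \emph{Piecewise linear concordances and isotopies}, Mem. Amer. Math. Soc. \textbf{153}.

\bibitem{toen} B.~To\"en, \emph{Operations on derived moduli spaces of branes}, arXiv:1307.0405.

\bibitem{whitehead} G.~W. Whitehead, \emph{On products in homotopy groups}, Ann. of Math. \textbf{47} (1946).

\end{thebibliography}
\end{document}
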